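\documentclass[11pt]{amsart}
\usepackage[british]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{theoA}{Theorem}
\renewcommand{\thetheoA}{\Alph{theoA}}
\newtheorem*{coro*}{Corollary}
\newtheorem{prop}{Proposition}[subsection]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{subsection}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\wt}{\widetilde}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Pic}{\mathrm{Pic}}
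\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Fil}{\mathrm{Fil}}

\title{Chow--Heegner points on Shimura curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C$ be a unitary Shimura curve attached to a CM extension $E$ of a totally real field $F$. The Hodge conjecture predicts that theta series of higher weight on $C$ give rise to algebraic points on abelian varieties in two ways: through generalised Heegner cycles, and through diagonal cycles. We prove the first prediction for every $F$ and every weight, and we express the points as Heegner points multiplied by values of theta functions. We prove the second on the part of the Jacobian of $C$ without complex multiplication.

The proofs use ball quotients of higher dimension. We also show that the first cohomology of a compact unitary ball quotient of dimension at least two, with coefficients in any tensor power of the standard local system, is an abelian motive.
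\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

This paper proves several consequences of the Hodge conjecture for unitary Shimura varieties over totally real fields, without constructing the algebraic cycles that should explain them. For modular curves, one of them is a conjecture of Bertolini, Darmon and Prasanna \cite{BDP2}.

\subsection*{The first cohomology of ball quotients}
Let $F$ be a totally real field and $E$ a CM extension of $F$. Fix an embedding $\iota\colon E\to\C$ and a CM type $\Phi$ containing $\iota$. If $V$ is an $E$-vector space and $\sigma\colon E\to\C$, put $V_\sigma=V\otimes_{E,\sigma}\C$. A hermitian space over $E$ is called \emph{positive} if it is positive definite at all real places. It is \emph{of ball type} if it has signature $(n,1)$ at the place below $\iota$ and is positive definite at the others.

Let $V$ be of ball type and let $G=\SU(V)$. The negative lines $z\subset V_\iota$ form a complex ball $\cD(V)$ of dimension $n$. For a neat congruence subgroup $\Gamma\subset G(F)$, put $S=S_\Gamma=\Gamma\backslash\cD(V)$. Give $V\otimes\R=\bigoplus_{\sigma\in\Phi}V_\sigma$ the complex structure which is $-i$ on $z$ and $i$ on the orthogonal complement of $z$. This defines, up to isogeny, a polarised abelian scheme $\cA\to S$ with an action of $E$, whose first homology is the local system $V$. Both $S$ and $\cA$ are defined over $\Qb$.

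The cohomology of $S$ with coefficients in a tensor power of $V^\vee$ (duals and tensor powers being taken over $\Q$) is a direct summand of the cohomology of a power of $\cA$. It is therefore a motive over $\Qb$; we use the word in the sense of Nori (\S\ref{ss:nori}). A motive is \emph{abelian} if it lies in the Tannakian category generated by the $H^1$ of abelian varieties.

\begin{theoA}\label{A}
Suppose that $F\neq\Q$ and $n\geq2$. For every $m\geq 0$, the motive $H^1(S,(V^{\otimes m})^\vee)$ is abelian.
\end{theoA}

By a theorem of Andr\'e \cite{And}, the Hodge classes in the tensor product of this motive with the cohomology of any abelian variety over $\Qb$ are then motivated, and hence absolute Hodge. For $m=0$ the theorem is trivial, because of the Albanese variety. For $m>0$ there is no such general construction.

\subsection*{Heegner cycles on Shimura curves and the main theorem}
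A \emph{weight} is a family $r=(r_\sigma)$ of nonnegative integers, indexed by the embeddings of $E$, whose support is contained in some CM type. Put $|r|=\sum r_\sigma$ and
$$V^r=\bigotimes_\sigma\Sym^{r_\sigma}V_\sigma\subset\Sym^{|r|}_\Q(V)\otimes\C .$$
The sum of the $V^r$ with $|r|=m$ is the complexification of a rational subspace $V^{[m]}$ of $\Sym_\Q^m V$.

Let $\Sigma$ be a CM type containing $\iota$ and the support of $r$. The Weil representation attaches to a Schwartz function $\phi$ a closed holomorphic $1$-form $\eta^r(\phi)$ with values in the dual of $V^r$ (\S\ref{s:theta}). We call its cohomology class a \emph{theta class}. When $n=1$ these are modular forms of weight $r+2$ with complex multiplication by $E$. On a modular curve they are the series $\sum_{x\in E}\phi(x)x^{r+1}q^{cx\bar x}$, with $c\in\Q_{>0}$.

Assume now that $n=1$, and write $C$ for the Shimura curve $S$. Fix $m\geq1$ and put $W=V^{[m]}$. Let $z$ be a \emph{special} point. This means that $z=L_\iota$ for an orthogonal decomposition $V=U\oplus L$ into lines, with $U$ positive. There is an exact sequence
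\begin{equation}\label{rel}
0\to W_z^\vee\to H^1(C,z;W^\vee)\to H^1(C,W^\vee)\to0.\tag{$*$}
\end{equation}
It defines an extension $e_z$ of $M_z=H^1(C,W^\vee)\otimes W_z$ by $\Q$, which is the Abel--Jacobi class of a generalised Heegner cycle in the fibre above $z$.

Let $N_z\subset M_z$ be the smallest Hodge substructure whose complexification contains the elements $\eta^r(\phi)\otimes u$, where $\eta^r(\phi)$ is a theta class on $C$ with $|r|=m$ and $u\in U^r$. Let $B$ be an abelian variety over $\Qb$, and let $\alpha\colon H^1(B,\Q)\to N_z$ be a morphism of Hodge structures. The \emph{complex Chow--Heegner point} attached to $\alpha$ is
$$P_\alpha=\alpha^*e_z\in\Ext^1_{\rm MHS}(H^1(B,\Q),\Q)=B(\C)\otimes\Q .$$
On a modular curve, its logarithm is an Eichler integral $\int_{i\infty}^{z}f(\tau)(\tau-\bar z)^m\,d\tau$.

\begin{theoA}\label{B}
Let $C$, $m$ and $z$ be as above.
\begin{enumerate}
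\item There is a pair $(B,\alpha)$ for which $\alpha$ is an isomorphism.
\item For every pair $(B,\alpha)$, the map $\alpha$ is a morphism of motives, and $P_\alpha\in B(\Qb)\otimes\Q$.
\item Suppose that $C$, $z$, $B$ and $\cA$ with its $E$-action are defined over a number field $k$. If $\alpha\otimes\Q_\ell$ commutes with $\Gal(\Qb/k)$ for some prime $\ell$, then $P_\alpha\in B(k)\otimes\Q$.
\end{enumerate}
\end{theoA}

The case of modular curves is the conjecture of \cite{BDP2}. We translate it into the language of that paper in \S\ref{ss:bdp}.

\subsubsection*{The formula}
Let $\cP$ be the complex vector space generated by symbols $\langle P,\omega\rangle$, for $B$ an abelian variety over $\Qb$, $P\in B(\Qb)$ and $\omega\in H^1(B,\C)$. The symbols are additive in $P$ and linear in $\omega$, and they satisfy $\langle f(P),\omega\rangle=\langle P,f^*\omega\rangle$ for homomorphisms $f$. By Poincar\'e reducibility, $\cP$ is the direct sum of the spaces $B(\Qb)\otimes_{\mathrm{End}(B)}H^1(B,\C)$ over the isogeny classes of simple $B$. Hence the symbols $\langle P,\omega\rangle$, for varying $\omega$, determine $P$ up to torsion. Theorem \ref{B} gives a linear map
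$$P_z\colon N_z\otimes\C\to\cP,\qquad P_z(\alpha(\omega))=\langle P_\alpha,\omega\rangle .$$

Let $U'$ be a second positive line such that $V'=U'\oplus L$ is anisotropic; this is automatic if $F\neq\Q$. Then $z$ is also a point of the compact Shimura curves attached to $V'$. Let $\xi$ be the canonical class of such a curve divided by its degree, so that $z-\xi$ is a Heegner point on its Jacobian.

\begin{theoA}\label{C}
Let $r\neq0$ and $u\in U^r$. For all Schwartz functions $\phi$, $\phi'$, $\chi$ attached to $U$, $U'$, $L$ respectively,
$$\theta_{U'}(1,\phi')\cdot P_z\big(\eta^r(\phi\otimes\chi)\otimes u\big)=\theta_U(u,\phi)\cdot\big\langle z-\xi,\ \eta^0(\phi'\otimes\chi)\big\rangle .$$
\end{theoA}

Here $\theta_U(u,\phi)$ is a Taylor coefficient of order $r$ of a theta function on a CM abelian variety, defined in \eqref{thetaU}. One can always choose $\phi'$ so that $\theta_{U'}(1,\phi')=1$. Thus the Chow--Heegner point depends on the weight only through a scalar. Scalars of this kind give square roots of central Hecke $L$-values \cite{RVZ,Yang}, and such square roots also appear in the $p$-adic formulas and numerical experiments of \cite{BDP2}. We do not compare normalising constants with that paper.

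\subsection*{Application to diagonal cycles}
Let $N\subset H^1(C,W^\vee)$ be the smallest Hodge substructure whose complexification contains the theta classes. A Hodge class $\zeta\in N\otimes N(m+1)$ determines a class $\Delta_\zeta\in\Pic(C_\C)\otimes\Q$ (\S\ref{s:diag}). If $\zeta$ comes from an algebraic correspondence, $\Delta_\zeta$ is obtained by intersecting it with the diagonal. This is the analogue in higher weight of the construction studied in \cite{DRS}. In general $\zeta$ is not known to be algebraic.

\begin{theoA}\label{D}
Let $J$ be the Jacobian of the smooth completion of $C$, and let $J^{\rm cm}$ be its largest abelian subvariety of CM type. Then $\Delta_\zeta$ is the sum of an element of $\Pic(C_{\Qb})\otimes\Q$ and the image of an element of $J^{\rm cm}(\C)\otimes\Q$.
\end{theoA}

In particular, these classes give algebraic points on every elliptic curve without complex multiplication which is a quotient of $J$.

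\subsection*{Plan of the proof}
Consider the surface attached to $\wt V=U\oplus U'\oplus L$. It contains the curves attached to $V=U\oplus L$ and $V'=U'\oplus L$, and they cross at $z$. A theta class on the first curve extends to the surface. Along the second curve the line $U^r$ is a constant local system, so the $U^r$-component of the extended class is a differential with trivial coefficients.

We compute the cohomology of the surface relative to $z$ by restricting to each curve in turn. The first curve gives $e_z$. The second gives the Abel--Jacobi class of a divisor, up to a constant of integration. We remove the constant using the fact that a Weil representation of $\SL_2$ has no invariant linear form. The same restriction map, applied to all Hecke translates of a class, is injective. This proves Theorem \ref{A} and shows that $\alpha$ is motivic.

\subsection*{Perspective}
Bertolini, Darmon and Prasanna \cite{BDP2} work over $\Q$. They prove the rationality of a $p$-adic analogue of $P_\alpha$ using $p$-adic Rankin $L$-functions \cite{BDP1}, and they check the complex statement numerically in several cases. To our knowledge the complex statement has not been proved in the literature beyond the few cases where the algebraic cycle is known. That cycle remains missing here: our morphisms of motives are not shown to come from correspondences. We also do not prove that the component of $\Delta_\zeta$ in $J^{\rm cm}$ is algebraic.

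Several of our tools have a long history. Theta $1$-forms on ball quotients go back to Kazhdan \cite{Kaz} and Borel--Wallach \cite[Ch.~VIII]{BW}; see also \cite{BMM}. The injectivity of restriction to Hecke translates of a curve is due to Oda \cite{Oda} for trivial coefficients, and was extended in \cite{CV}. Passing to a larger Shimura variety is a device of Yuan--Zhang--Zhang \cite{YZZ}, and Ichino--Prasanna \cite{IP} use it to compare Hodge and Tate classes. The removal of the constant is in the spirit of the Manin--Drinfeld argument. The shape of Theorem \ref{C} recalls the factorisation formula of Rodriguez Villegas and Zagier \cite{RVZ}.

\subsection*{Notation}
\begin{itemize}
\item $\Qb$ is the algebraic closure of $\Q$ in $\C$, and cohomology is Betti cohomology;
\item $F_\infty=F\otimes\R$, and $\A$, $\A^\infty$ are the ad\`eles and finite ad\`eles of $F$;
\item $h$ is the hermitian form, and direct sums of hermitian spaces are orthogonal;
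\item a representation of $G$ and the local system it defines have the same name;
\item if $\eta$ is a form on $\cD(V)$ with values in the dual of a representation $Y$, and $y\in Y$, then $\eta(y)$ is a scalar form. For $g\in G(F_\infty)$, we define $g^*\eta$ by letting $(g^*\eta)(y)$ be the pullback of $\eta(gy)$ under $g$.
\end{itemize}

\part{Theta forms}

\section{The Weil representation}

\subsection{Definitions}\label{ss:weil}
Fix $\delta\in E^\times$ with $\bar\delta=-\delta$. A hermitian space $V$ becomes a symplectic space over $\Q$ under $(x,y)=\mathrm{Tr}_{E/\Q}(\delta h(x,y))$. Let $\cS_\infty(V)\otimes\cS(V)$ be the smooth Schr\"odinger representation of its ad\`elic Heisenberg group, written as the product of its archimedean and finite parts. Let $\theta$ be the theta functional on it \cite{Weil}. The metaplectic cover splits over $G(\A)$, compatibly with the rational splitting \cite[\S3.1]{GR}. So $G(\A)$ acts by a representation $\omega$, and $\theta$ is invariant under $G(F)$. For an orthogonal sum, the representations of the Heisenberg group and the theta functionals are tensor products.

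The Lie algebra of the real Heisenberg group makes $V\otimes\C=\bigoplus_\sigma V_\sigma$ act on $\cS_\infty(V)$, with $[x,y]=2\pi i(x,y)$. The space $V_\sigma$ commutes with $V_{\sigma'}$ unless $\sigma'=\bar\sigma$. If $x\in V_\sigma$ and $x^*$ is its adjoint, then
$$[x,x^*]=c_\sigma h(x,x),$$
where $c_\sigma$ is a fixed nonzero real multiple of $\mathrm{Im}\,\sigma(\delta)$. Thus $\Sigma=\{\sigma:c_\sigma<0\}$ is a CM type, and every CM type arises from some $\delta$. We always assume that $\iota\in\Sigma$, and in the definition of theta classes we allow every such $\delta$. In Theorem \ref{C} the same $\delta$ is used throughout.

Let $\mathfrak l\subset V\otimes\C$ be a Lagrangian on which $[x,x^*]$ is positive definite. The vectors of $\cS_\infty(V)$ killed by $\mathfrak l$ form a line, spanned by a Gaussian. If $U$ is positive, this applies to $\bigoplus_{\sigma\in\Sigma}U_{\bar\sigma}$. We fix a Gaussian $\varphi_U$ for it. For $u$ in the symmetric algebra of $\bigoplus_{\sigma\in\Sigma}U_\sigma$ and $\phi\in\cS(U)$, put
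\begin{equation}\label{thetaU}
\theta_U(u,\phi)=\theta(u\varphi_U\otimes\phi).
\end{equation}

\begin{lemm}\label{jets}
If $u\ne0$, the linear form $\theta_U(u,\cdot)$ is nonzero.
\end{lemm}
\begin{proof}
We have $u\varphi_U\neq0$, as one sees in the Fock model. In the Schr\"odinger model $\theta(\varphi\otimes\phi)=\sum_x\varphi(x)\phi(x)$, where $x$ runs over a rational Lagrangian. Let $\phi$ run over the characteristic functions of smaller and smaller neighbourhoods of a rational point $x$. Then the sum tends to $\varphi(x)$. So $\theta(\varphi\otimes\cdot)=0$ only if $\varphi=0$.
\end{proof}

\subsection{The Gaussian on the ball}
Let $V$ be of ball type. For $z\in\cD(V)$, let $z^\circ\subset V_{\bar\iota}$ be the annihilator of $z$. The Lagrangian
$$\mathfrak l_z=z\oplus z^\circ\oplus\bigoplus_{\sigma\in\Sigma,\,\sigma\neq\iota}V_{\bar\sigma}$$
satisfies the positivity condition above. For a generator $\nu$ of $z$, let $\nu'\in V_{\bar\iota}$ be any element with $[\nu',\nu]=1$. It is unique modulo $z^\circ$.

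\begin{lemm}\label{gauss}
There is a smooth family of nonzero vectors $\varphi_\nu\in\cS_\infty(V)$, indexed by the negative vectors $\nu\in V_\iota$, such that $\varphi_\nu$ is killed by $\mathfrak l_{\C\nu}$ and
$$\varphi_{\lambda g\nu}=\lambda^{-1}\omega(g)\varphi_\nu,\qquad\partial_a\varphi_\nu=a\,\nu'\varphi_\nu$$
for $\lambda\in\C^\times$, $g\in G(F_\infty)$ and $a\in V_\iota$. Here $\partial_a$ is the directional derivative. In particular the family is holomorphic.
\end{lemm}
\begin{proof}
Let $(b_j)$ be a union of bases of the $V_\sigma$, $\sigma\in\Sigma$. Let $(b'_j)$ be the basis of $\bigoplus_{\sigma\in\Sigma}V_{\bar\sigma}$ with $[b'_j,b_k]=\delta_{jk}$. For $X$ in the Lie algebra of $G(F_\infty)$,
$$d\omega(X)=\sum_j(Xb_j)\,b'_j .$$
Indeed both sides are Lie algebra homomorphisms, and they have the same commutators with $V\otimes\C$. So they differ by a character of a perfect Lie algebra.

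Let $\varphi$ be killed by $\mathfrak l_{\C\nu}$, and take $\nu$ as one of the $b_j$. All the other $b'_j$ lie in $\mathfrak l_{\C\nu}$, so
\begin{equation}\label{domega}
d\omega(X)\varphi=(X\nu)\,\nu'\varphi .
\end{equation}
Moreover $\nu\nu'\varphi=(\nu'\nu-1)\varphi=-\varphi$. The stabiliser of $\C\nu$ in $G(F_\infty)$ is connected. It therefore acts on $\varphi$ by the inverse of the character through which it acts on $\nu$.

Now fix $\nu_0$ and a Gaussian $\varphi_{\nu_0}$. The group $\C^\times\times G(F_\infty)$ is transitive on negative vectors. By what we have just seen, the first formula of the lemma defines $\varphi_\nu$ without ambiguity. The second formula holds for $a=X\nu$ by \eqref{domega}, and for $a\in\C\nu$ because $\nu\nu'\varphi_\nu=-\varphi_\nu$. These vectors span $V_\iota$ over $\R$.
\end{proof}

\subsection{Coinvariants}

\begin{lemm}\label{coinv}
Let $V=V'\oplus U$, with $V'$ a plane of ball type, and let $G'=\SU(V')$. For each $\phi\in\cS(V)$ there are finitely many $g_j\in G'(F)$ and $a_j\in\C$ such that
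$$\sum a_j=1,\qquad\sum a_j\,\omega(g_j^{-1})\phi=0 .$$
\end{lemm}
\begin{proof}
Choose a finite place $v$ of $F$, inert in $E$, at which $V'$ is isotropic. Then $G'(F_v)\cong\SL_2(F_v)$. This group has no nontrivial character, so its splitting is unique. As a representation of it, $\cS(V)$ is therefore a direct sum of copies of the usual Weil representation on the Schwartz functions on $E_v$. In that representation the unipotent and diagonal elements act by
$$\omega(n(b))f(x)=\psi(bx\bar x)f(x),\qquad\omega(d(t))f(x)=\varepsilon(t)|t|f(tx),$$
where $\psi$ is a nontrivial additive character and $\varepsilon$ is the quadratic character of $E_v/F_v$.

Choose $t$ with $c=\varepsilon(t)|t|\neq1$. Then $\phi_1=(1-c)^{-1}(\omega(d(t))-c)\phi$ vanishes at $x=0$, hence near $x=0$. As $E_v$ is a field, $x\bar x$ is bounded away from zero on the support of $\phi_1$. So the average of $\omega(n(b))\phi_1$ over a large enough compact subgroup of $F_v$ is zero. This average is a finite sum. We obtain a relation of the required form with $g_j\in G'(F_v)$.

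By strong approximation, $G'(F)$ is dense in $G'(\A^\infty)$. So each $g_j^{-1}$ can be replaced by a rational element having the same effect on $\phi$.
\end{proof}

\section{Theta forms with coefficients}\label{s:theta}

\subsection{Construction}
Let $V$ be of ball type, and let $r$ be supported on $\Sigma$. The elements of $V^r$ are polynomials in commuting operators, so they act on $\cS_\infty(V)$. For $\phi\in\cS(V)$ and $w\in V^r$, define a $1$-form on the cone of negative vectors by
$$\eta^r(\phi)(w)_\nu(a)=\theta(w\,a\,\varphi_\nu\otimes\phi),\qquad a\in V_\iota .$$
We say that a $1$-form $\eta$ on $\cD(V)$ with values in $(V^r)^\vee$ is \emph{extreme} if it is closed and holomorphic, and if $\eta(w)$ vanishes at $z$ whenever $w$ is divisible by a generator of $z$.

\begin{prop}\label{form}
The form $\eta^r(\phi)$ descends to an extreme form on $\cD(V)$. For $g\in G(F)$ we have $g^*\eta^r(\phi)=\eta^r(\omega(g^{-1})\phi)$.
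\end{prop}
\begin{proof}
The operators $w$, $a$ and $\nu$ commute, and $\nu\varphi_\nu=0$. So the form vanishes when $a=\nu$, and also when $\nu$ divides $w$. By Lemma \ref{gauss} it is holomorphic and invariant under scaling, so it descends. It is closed because $\partial_b(a\varphi_\nu)=ab\,\nu'\varphi_\nu$ is symmetric in $a$ and $b$. Finally $(gw)(ga)\varphi_{g\nu}=\omega(g)(wa\varphi_\nu)$, and $\theta$ is invariant under $G(F)$.
\end{proof}

In particular $\eta^r(\phi)$ has a class in $H^1(S_\Gamma,(V^r)^\vee)$ whenever $\Gamma$ fixes $\phi$. Like any theta series, it has moderate growth.

\subsection{Restriction}
Let $V=V'\oplus U$, with $V'$ of ball type and $U$ positive. Normalise the Gaussians so that $\varphi^V_{\nu_0}=\varphi^{V'}_{\nu_0}\otimes\varphi_U$ for one negative vector $\nu_0\in V'_\iota$. By the differential equation of Lemma \ref{gauss}, the same identity holds for all negative $\nu\in V'_\iota$. For $w\in V'^{\,r-s}$ and $u\in U^s$, we get
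\begin{equation}\label{restr}
\eta^r(\phi'\otimes\phi)(wu)\big|_{\cD(V')}=\theta_U(u,\phi)\cdot\eta^{r-s}(\phi')(w).
\end{equation}
In Theorem \ref{C}, we fix $\nu_0\in L_\iota$ and Gaussians for $U$, $U'$ and $L$. All the other Gaussians are normalised by taking tensor products.

\subsection{Modular curves}\label{ss:modular}
Let $F=\Q$ and let $V_0=\Q^2$ be the standard symplectic plane. Let $V=V_0\otimes E$, with the associated hermitian form. Then $G=\SL_2$ and $V_\iota=V_0\otimes\C$. The ball is the upper half-plane, and $\cA$ is the tensor product of the universal elliptic curve with $E$. The special points are the points with complex multiplication by $E$.

Realise the Weil representation on functions on the ad\`eles of $E$. The Gaussian at the point $\tau$ is $\exp(2\pi i c\tau x\bar x)$, where $c\in\Q_{>0}$ can be chosen freely by scaling $\delta$. After replacing $x$ by $\bar x$ if necessary, $V_\iota$ acts through the operators $x$ and $\partial/\partial\bar x$. So $a\in V_\iota$ multiplies $x^k\exp(2\pi ic\tau x\bar x)$ by $\lambda_\tau(a)x$, where $\lambda_\tau$ is a linear form vanishing on the line corresponding to $\tau$. Up to a constant, therefore,
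$$\eta^m(\phi)=\sum_{x\in E}\phi(x)x^{m+1}e^{2\pi ic\tau x\bar x}\ \lambda_\tau^m\,d\tau .$$
The theta series of a Hecke character of $E$ is a sum over ideal classes of series of this shape. So the class of any cusp form of weight $m+2$ with complex multiplication by $E$ is a sum of theta classes.

\part{Motives}

\section{Motives and algebraic points}

\subsection{Nori motives}\label{ss:nori}
We recall what we need from \cite[Chs.~9--10]{HMS} and \cite{Ara}. There is a pro-algebraic group $\cG$ over $\Q$ which acts on $H^i(X,Y;\Q)$ for every variety $X$ over $\Qb$ and every closed subvariety $Y$. The action commutes with pullbacks, boundary maps and products. A \emph{motive} is a finite-dimensional representation of $\cG$. It has a functorial mixed Hodge structure, and its tensor product with $\Q_\ell$ has a functorial action of an open subgroup of $\Gal(\Qb/\Q)$. The weight filtration is a filtration by submotives. The pure motives form a semisimple category, equivalent to Andr\'e's.

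A \emph{complex motive} is a finite-dimensional representation of $\cG_\C$. The groups $\Hom$ and $\Ext^1$ commute with extension of scalars from $\Q$ to $\C$. The steps of the weight and Hodge filtrations define exact functors on complex motives.

Let $B$ and $B'$ be abelian varieties over $\Qb$. Every morphism of Hodge structures $H^1(B)\to H^1(B')$ comes from $\Hom(B',B)\otimes\Q$, and so is a morphism of motives. The motives $H^1(B,\{0,P\})$ define a homomorphism
$$\kappa\colon B(\Qb)\otimes\Q\to\Ext^1_\cG(H^1(B),\Q),$$
functorial in $B$. Its Hodge realisation is the inclusion into $B(\C)\otimes\Q$, so $\kappa$ is injective. Its $\ell$-adic realisation is the Kummer map. If $x\neq y$ are points of a smooth projective curve $C$, the class of $H^1(C,\{x,y\})$ is $\kappa(x-y)$. We fix signs by this requirement.

\subsection{Algebraic extensions}
Say that a complex motive $Q$ is \emph{of degree one} if it embeds in $H^1(B,\C)$ for some $B$ over $\Qb$. Such motives are semisimple, and are stable under sums and subquotients. For such a $Q$, say that $e\in\Ext^1(Q,\C)$ is \emph{algebraic} if
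$$e=\sum f_j^*\kappa(P_j)$$
for some morphisms $f_j\colon Q\to H^1(B_j,\C)$ and points $P_j\in B_j(\Qb)$. In that case put
$$\langle e,x\rangle=\sum\langle P_j,f_j(x)\rangle\in\cP\qquad(x\in Q).$$

This does not depend on the expression of $e$. Indeed, choose a split surjection $\pi\colon H^1(B,\C)\to Q$. The maps $f_j\pi$ come from elements $f'_j\in\Hom(B_j,B)\otimes\C$. The element $P=\sum f'_j(P_j)$ of $B(\Qb)\otimes\C$ is determined by $\kappa(P)=\pi^*e$, and $\langle e,\pi(\omega)\rangle=\langle P,\omega\rangle$. It is clear that $\langle f^*e,x\rangle=\langle e,f(x)\rangle$ for a morphism $f$ of motives of degree one.

\begin{lemm}\label{descent}
Let $M$ be a motive and $e\in\Ext^1_\cG(M,\Q)$. Let $Q\subset M\otimes\C$ be the sum of all the submotives of degree one on which $e$ is algebraic. Then there are an abelian variety $B_0$ over $\Qb$, a point $P_0\in B_0(\Qb)\otimes\Q$ and an embedding of motives $\alpha_0\colon H^1(B_0)\to M$ such that
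$$Q=\alpha_0(H^1(B_0,\C)),\qquad\alpha_0^*e=\kappa(P_0).$$
\end{lemm}
\begin{proof}
Write $Q=Q_1+\dots+Q_k$, with $e$ algebraic on each $Q_j$. The surjection $\bigoplus Q_j\to Q$ splits. So $Q$ has degree one and $e$ is algebraic on it.

The subspace $Q$ is stable under $\mathrm{Aut}(\C)$, because $\cG$, $e$ and the classes $\kappa(P)$ are defined over $\Q$. Hence $Q=Q_0\otimes\C$ for a submotive $Q_0\subset M$. An embedding $Q\to H^1(B,\C)$ is a linear combination of morphisms $Q_0\to H^1(B)$, and these embed $Q_0$ in a power of $H^1(B)$. By Poincar\'e reducibility, $Q_0\cong H^1(B_0)$ for some $B_0$. The restriction of $e$ to $Q_0$ is rational, and lies in the complex span of the image of $\kappa$. So it lies in that image.
\end{proof}

\section{The cohomology of ball quotients}

\subsection{The tower of motives}\label{ss:tower}
Let $V$ be of ball type, with $n\geq1$. The following are defined over $\Qb$, by the theory of canonical models \cite{Del}: the varieties $S_\Gamma$ and the schemes $\cA$; the isomorphisms and quasi-isogenies given by elements of $G(F)$; the special points; and the maps attached to subspaces $V'\subset V$ of ball type. If $V=V'\oplus U$, the restriction of $\cA$ is isogenous to the product of the abelian scheme of $V'$ and a constant CM abelian variety with homology $U$. In particular $U^r$ is a complex motive.

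Let $Z\subset S$ be a closed subvariety. By the Leray spectral sequence, $H^i(S,Z;(V^{\otimes m})^\vee)$ is the subspace of $H^{m+i}(\cA^m,\cA_Z^m)$ on which multiplication by $(k_1,\dots,k_m)$ acts as $k_1\cdots k_m$. So it is a motive. Using the actions of $E$ and of the symmetric group, we obtain motives with coefficients in $(V^{[m]})^\vee$, and complex motives with coefficients in $(V^r)^\vee$. Put
$$\sH^r(V)=\varinjlim_\Gamma H^1(S_\Gamma,(V^r)^\vee).$$
The transition maps are injective, and each $g\in G(F)$ acts by a morphism of motives $g^*$. Statements about $\sH^r(V)$ are to be read on its finite-dimensional submotives.

At $z$, the last nonzero step $\Fil^p$ of the Hodge filtration on $(V^r)^\vee$ consists of the linear forms which vanish on the multiples of $z$. The Hodge filtration on cohomology is induced by that of the de Rham complex, with logarithmic poles if $S$ is not compact \cite{Zuc,HZ}. Therefore
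\begin{equation}\label{top}
\Fil^{p+1}H^1(S,(V^r)^\vee)=\{\text{classes of extreme forms of moderate growth}\}.
\end{equation}

\subsection{Restriction to curves}
Let $n\geq2$, and write $V=V'\oplus U$ with $V'$ an anisotropic plane of ball type. Put $G'=\SU(V')$. The curves attached to $V'$ are compact.

The group $G(F_\infty)$ is the product of $\SU(n,1)$ and a compact group. Let $Y'$ be an irreducible representation of the compact factor, and let $Y=\Sym^kV_\iota\otimes Y'$. The definition of an extreme form makes sense for forms with values in $Y^\vee$.

\begin{lemm}\label{inj}
Let $y\in Y'$ be a nonzero vector fixed by $G'(F_\infty)$. Let $\eta$ be an extreme form on $S$ with values in $Y^\vee$. Suppose that for all $g\in G(F)$ and $b\in U_\iota$, the form $(g^*\eta)(b^k\otimes y)$ is exact on the curves of sufficiently deep level attached to $V'$. Then $\eta=0$.
\end{lemm}
\begin{proof}
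An exact holomorphic differential on a compact curve is zero. So the forms in question vanish on $\cD(V')$. As $G(F)$ is dense in $G(F_\infty)$, the same holds for all $g\in G(F_\infty)$. The compact factor acts trivially on the ball, and the translates of $y$ span $Y'$. Hence we may replace $y$ by any $y'\in Y'$.

Fix $z$ and $y'$, and identify the tangent space at $z$ with $z^\perp\subset V_\iota$. For $a,b\in z^\perp$ put $\beta(a,b)=\eta(b^k\otimes y')_z(a)$. This is linear in $a$ and a holomorphic polynomial in $b$. The group $\SU(n,1)$ is transitive on the ball, and the stabiliser of $z$ acts on $z^\perp$ as the full unitary group. So $\beta(a,b)=0$ whenever $a\perp b$.

Let $b_1,b_2\in z^\perp$ be orthonormal. For all $s\in\C$ we get
$$\beta(b_2,b_1+sb_2)=\bar s\,\beta(b_1,b_1+sb_2).$$
Both values of $\beta$ are holomorphic in $s$, so both vanish. Taking $s=0$ gives $\beta(b_1,b_1)=0$. Thus $\beta(\cdot,b_1)$ vanishes on $b_1$ and on its orthogonal complement, and $\beta=0$.
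\end{proof}

Restriction to $\cD(V')$, followed by the projection $(V^r)^\vee\to(U^r)^\vee$, gives a $G'(F)$-equivariant morphism of motives
$$\rho'\colon\sH^r(V)\to\sH^0(V')\otimes(U^r)^\vee .$$

\begin{prop}\label{degone}
Suppose that $n=2$, so that $U^r$ has rank one. Let $r$ be supported on a CM type containing $\iota$. The classes of extreme forms of moderate growth in $H=H^1(S,(V^r)^\vee)$ lie in a submotive $H'$ such that $H'\otimes U^r$ has degree one. In particular they have weight $|r|+1$.
\end{prop}
\begin{proof}
By \eqref{top} and Lemma \ref{inj}, there are finitely many $g\in G(F)$ such that the sum $R$ of the maps $\rho'\circ g^*$ is injective on $\Fil^{p+1}H$. The motive $R(H)$ is pure of weight $|r|+1$, and $R(H)\otimes U^r$ has degree one.

The weights of $H$ are at least $|r|+1$, since $\cA^{|r|}$ is smooth. So the submotive of $H$ of weight $|r|+1$ maps onto $R(H)$. Being semisimple, it contains a submotive $H'$ which maps isomorphically onto $R(H)$. If $x\in\Fil^{p+1}H$, there is an $x'\in\Fil^{p+1}H'$ with $R(x')=R(x)$. By injectivity, $x=x'$.
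\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Here $S$ is compact. We use the following description of its first cohomology \cite{Rag}, \cite[Chs.~VI--VII]{BW}. Let $Y=Y_\iota\otimes Y'$ be an irreducible representation of $G(F_\infty)$.
\begin{itemize}
\item We have $H^1(S,Y^\vee)=0$ unless $Y_\iota$ is $\Sym^kV_\iota$ or its complex conjugate, for some $k$.
\item If $Y_\iota=\Sym^kV_\iota$ with $k>0$, every class is represented by an extreme form.
\item If $k=0$, every class is represented by the sum of an extreme form and the conjugate of one.
\end{itemize}
Moreover $Y'$ has a nonzero vector fixed by $G'(F_\infty)$. Indeed, by the branching rule, every irreducible representation of $\SU(3)$ has a nonzero vector fixed by $\SU(2)$.

Let $I\subset V^{\otimes m}$ be the space of $G'$-invariants. It is $H^0(C',V^{\otimes m})$, for any curve $C'$ attached to $V'$. It is therefore a submotive of a fibre of $V^{\otimes m}$, and is abelian. Restriction to $C'$, cup product and integration along the fibres of $\cA^m$ give a morphism of motives
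$$\rho'_I\colon\varinjlim H^1(S_\Gamma,(V^{\otimes m})^\vee)\to\varinjlim H^1(C')\otimes I^\vee .$$

We claim that the maps $\rho'_I\circ g^*$, for $g\in G(F)$, are jointly injective. This can be checked on each irreducible summand $Y$ of $V^{\otimes m}\otimes\C$. There it follows from the description above and from Lemma \ref{inj} or its complex conjugate. When $k=0$, one also uses that holomorphic and antiholomorphic classes on $C'$ are independent.

So $H^1(S,(V^{\otimes m})^\vee)$ embeds in a finite sum of abelian motives $H^1(C')\otimes I^\vee$.
\end{proof}

\subsection{Relative cohomology}\label{ss:relative}
Keep the notation of the last subsection, with $n=2$, and let $r\neq0$. Then $(V^r)^\vee$ has no invariants. Let $z\in\cD(V')$ be special. We have exact sequences
$$0\to(V^r)_z^\vee\to H^1(S_\Gamma,z;(V^r)^\vee)\to H^1(S_\Gamma,(V^r)^\vee)\to0.$$
Push them out along $(V^r)^\vee_z\to(U^r)^\vee$ and tensor with $U^r$. This gives an extension $\epsilon_z$ of $\sH^r(V)\otimes U^r$ by $\C$. We now view $\rho'$ as a map $\sH^r(V)\otimes U^r\to\sH^0(V')$, and we write $\epsilon\circ f$ for the pullback of an extension $\epsilon$ along $f$.

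\begin{prop}\label{move}
For $g\in G'(F)$,
$$\epsilon_z-\epsilon_z\circ g^*=\kappa(z-gz)\circ\rho' .$$
\end{prop}
\begin{proof}
The map $g^*$ takes the exact sequence at $gz$ to the one at $z$. It commutes with the projections to $(U^r)^\vee$, because $g$ fixes $U$ pointwise. So $\epsilon_{gz}=\epsilon_z\circ g^*$. If $gz=z$ this proves the proposition.

Otherwise, take $\Gamma$ so small that $z$ and $gz$ are distinct in $S_\Gamma$, and let $Z=\{z,gz\}$. Before tensoring with $U^r$, the class $\epsilon_z-\epsilon_{gz}$ is the pushout of
$$0\to(V^r)^\vee_z\oplus(V^r)^\vee_{gz}\to H^1(S_\Gamma,Z;(V^r)^\vee)\to H^1(S_\Gamma,(V^r)^\vee)\to0$$
along the difference of the two projections to $(U^r)^\vee$. Both points lie on the curve $C'$ attached to $V'$ and $\Gamma\cap G'(F)$. Restrict to $C'$, and project the coefficients to the constant system $(U^r)^\vee$. This maps the sequence above to
$$0\to(U^r)^\vee\to H^1(C',Z)\otimes(U^r)^\vee\to H^1(C')\otimes(U^r)^\vee\to0 .$$
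The map on the left-hand terms is that same difference of projections, and the map on the right-hand terms is $\rho'$. The second sequence has class $\kappa(z-gz)$.
\end{proof}

\part{Main theorem and consequences}

\section{Proof of the main theorem}

\subsection{Shimura curves}\label{ss:main}
We return to the notation of the Introduction, so that $V=U\oplus L$ and $z=L_\iota$. Let $U'$ be a positive line such that $V'=U'\oplus L$ is anisotropic. If $F=\Q$, such a line exists because some positive rational numbers are not norms from $E$. Put
$$\wt V=U\oplus U'\oplus L=V\oplus U'=V'\oplus U .$$
Let $r\neq0$. Restriction to the two curves, followed by projection of the coefficients, gives morphisms
$$\sH^r(V)\otimes U^r\xleftarrow{\ \rho\ }\sH^r(\wt V)\otimes U^r\xrightarrow{\ \rho'\ }\sH^0(V').$$
We still write $e_z$ for the restriction of $e_z$ to the left-hand term. On the middle term we have the extension $\epsilon_z$ of \S\ref{ss:relative}. By functoriality of relative cohomology,
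\begin{equation}\label{first}
\epsilon_z=e_z\circ\rho .
\end{equation}

\begin{prop}\label{key}
Let $u\in U^r$, $\phi\in\cS(U)$ and $\chi\in\cS(L)$, and put $x=\eta^r(\phi\otimes\chi)\otimes u$. Then $x$ lies in a submotive of degree one on which $e_z$ is algebraic. For all $\phi'\in\cS(U')$,
$$\theta_{U'}(1,\phi')\,\langle e_z,x\rangle=\theta_U(u,\phi)\,\langle z-\xi,\eta^0(\phi'\otimes\chi)\rangle .$$
\end{prop}
\begin{proof}
Let $\wt x=\eta^r(\phi\otimes\phi'\otimes\chi)\otimes u$, and let $\wt Q$ be the complex motive it generates. By Propositions \ref{form} and \ref{degone}, $\wt Q$ has degree one. By \eqref{restr},
\begin{equation}\label{two}
\rho(\wt x)=\theta_{U'}(1,\phi')\,x,\qquad\rho'(\wt x)=\theta_U(u,\phi)\,\eta^0(\phi'\otimes\chi).
\end{equation}

By Lemma \ref{coinv} and Proposition \ref{form}, there are $g_j\in G'(F)$ and $a_j\in\C$, with $\sum a_j=1$, such that $T=\sum a_jg_j^*$ kills $\wt x$. As $T$ is a morphism of motives, it kills $\wt Q$. By \eqref{first} and Proposition \ref{move}, on $\wt Q$ we have
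\begin{equation}\label{main}
e_z\circ\rho=\epsilon_z-\epsilon_z\circ T=\sum a_j\,\kappa(z-g_jz)\circ\rho' .
\end{equation}
So $e_z\circ\rho$ is algebraic on $\wt Q$. The surjection $\wt Q\to\rho(\wt Q)$ splits. Hence $\rho(\wt Q)$ has degree one, and $e_z$ is algebraic on it. By Lemma \ref{jets} we may choose $\phi'$ with $\theta_{U'}(1,\phi')=1$, and then $x\in\rho(\wt Q)$. This proves the first assertion.

Now let $\phi'$ be arbitrary, and put $y=\rho'(\wt x)$. By \eqref{main},
$$\langle e_z,\rho(\wt x)\rangle=\sum a_j\langle z-g_jz,y\rangle=\langle z-\xi,y\rangle-\sum a_j\langle g_jz-\xi,y\rangle .$$
The class $\xi$ is preserved by pushforward along isomorphisms and \'etale covers. So the last sum equals $\langle z-\xi,\sum a_jg_j^*y\rangle$. This is zero, because $\sum a_jg_j^*y=\rho'(T\wt x)=0$. We conclude by \eqref{two}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{B} and \ref{C}]
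Apply Lemma \ref{descent} to $(M_z,e_z)$. We have $\cS(V)=\cS(U)\otimes\cS(L)$. So by Proposition \ref{key}, each of the elements defining $N_z$ generates a motive of degree one on which $e_z$ is algebraic. Hence $N_z\subset\alpha_0(H^1(B_0))$. A Hodge substructure of $H^1(B_0)$ is the $H^1$ of a quotient of $B_0$, and this proves part (1).

Any $\alpha$ factors through a morphism of Hodge structures $H^1(B)\to H^1(B_0)$. So $\alpha=\alpha_0\circ f^*$ for some $f\in\Hom(B_0,B)\otimes\Q$. Therefore $\alpha$ is a morphism of motives, and
\begin{equation}\label{motivic}
\alpha^*e_z=\kappa(f(P_0))\quad\text{in }\Ext^1_\cG(H^1(B),\Q).
\end{equation}
Taking Hodge realisations gives $P_\alpha=f(P_0)$, which is part (2). It also follows that $P_z(x)=\langle e_z,x\rangle$, so Theorem \ref{C} is the formula of Proposition \ref{key}.

For part (3), the $\ell$-adic realisation of \eqref{rel} is a sequence of representations of $\Gal(\Qb/k)$. Pulling back along $\alpha\otimes\Q_\ell$ gives a class $c\in H^1(k,V_\ell B)$. By \eqref{motivic}, there is a finite Galois extension $k'/k$ such that $P_\alpha\in B(k')\otimes\Q$ and the restriction of $c$ to $k'$ is the Kummer class of $P_\alpha$. That restriction is fixed by $\Gal(k'/k)$. The Kummer map on $B(k')\otimes\Q$ is equivariant, and it is injective by the Mordell--Weil theorem. So $P_\alpha$ is fixed by $\Gal(k'/k)$.
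\end{proof}

\subsection{Kuga--Sato varieties}\label{ss:bdp}
Let $F=\Q$ and $m\geq1$, and let $A$ be an elliptic curve over $\Qb$ with complex multiplication by $E$. Let $X$ be the product of $A^m$ and the Kuga--Sato variety of dimension $m+1$ over a modular curve $X_1(N_0)$, with $N_0>4$. Let $\Delta$ be a generalised Heegner cycle on $X$ \cite[\S2]{BDP1}. It is obtained by applying a projector $\varepsilon_X$ to the $m$-th power of the graph of an isogeny $A\to A'$. It lies in a fibre $X_z=A'^m\times A^m$ and is homologically trivial on $X$. Let $\eta_A$ be a nonzero antiholomorphic differential on $A$. For a cusp form $f$ of weight $m+2$, let $\omega_f$ be the associated holomorphic $(m+1)$-form.

\begin{coro*}
Let $B$ be an abelian variety over $\Qb$. Let $\alpha\colon H^1(B,\Q)\to H^{2m+1}(X,\Q)(m)$ be a morphism of Hodge structures. Suppose that $\alpha$ takes each holomorphic differential to a class $\omega_f\wedge\eta_A^m$, with $f$ in the span of the forms with complex multiplication by $E$. Then the induced map from the intermediate Jacobian of $X$ to $B(\C)\otimes\Q$ sends the Abel--Jacobi image of $\Delta$ to a point $P(\Delta)\in B(\Qb)\otimes\Q$.

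If $X$, $B$ and $\alpha\otimes\Q_\ell$ are defined over a number field $k$, then $P(\sigma\Delta)=\sigma P(\Delta)$ for all $\sigma\in\Gal(\Qb/k)$.
\end{coro*}
\begin{proof}
Consider the exact sequence
$$0\to\varepsilon_XH^{2m}(X_z)\to\varepsilon_XH^{2m+1}(X,X_z)\to\varepsilon_XH^{2m+1}(X)\to0 .$$
Its pushout along integration over $\Delta$ is the Abel--Jacobi class of $\Delta$, in the Hodge and in the $\ell$-adic realisation \cite[\S9]{Jan}.

Let $V_0$ be as in \S\ref{ss:modular}, and put $W_0=\Sym^mV_0$. Restrict to the part of $X$ above the open modular curve. By \cite[\S2.2]{BDP1}, this embeds the sequence into the tensor product of $\Sym^mH^1(A)$ with the sequence \eqref{rel} for $W_0$. Integration over $\Delta$ identifies $\Sym^mH^1(A)(m)$ with $W_{0,z}$. So the Abel--Jacobi class is the restriction of the extension $e_z$ formed with $W_0$.

We have $W_0\otimes\C=\Sym^mV_\iota$. Comparing Hodge types, $\eta_A^m$ corresponds to a generator of $\Sym^mU_\iota$. By \S\ref{ss:modular}, $\omega_f$ is a sum of theta classes. Lemma \ref{descent} and Proposition \ref{key} now give \eqref{motivic} exactly as before. So $P(\Delta)$ is algebraic, and over a large enough number field its Kummer class is the image of the $\ell$-adic Abel--Jacobi class of $\Delta$. The last assertion follows, since the $\ell$-adic Abel--Jacobi map is equivariant and the Kummer map is injective.
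\end{proof}

\section{Diagonal cycles}\label{s:diag}

\subsection{The class $\Delta_\zeta$}
Let $X$ be a smooth complex variety and $Y$ a polarisable variation of Hodge structure on it. The absolute Hodge cohomology groups $H^i_\cH(X,Y)$ have pullbacks and cup products, and they sit in exact sequences \cite{Bei,Sai}
\begin{equation}\label{abs}
0\to\Ext^1_{\rm MHS}(\Q,H^{i-1}(X,Y))\to H^i_\cH(X,Y)\to\Hom_{\rm MHS}(\Q,H^i(X,Y))\to0 .
\end{equation}
By the theorems of Abel and Lefschetz, $H^2_\cH(X,\Q(1))=\Pic(X)\otimes\Q$.

Let $C$, $W$, $N$ and $\zeta$ be as in the Introduction. The Hodge structure $N$ is pure of weight $m+1$, by Proposition \ref{key}. Since $H^0(C,W^\vee)=0$, the inclusion of $N$ in $H^1(C,W^\vee)$ lifts to a unique class $\mu\in H^1_\cH(C,N^\vee\otimes W^\vee)$. The polarisation of $\cA$ gives a pairing $W^\vee\otimes W^\vee\to\Q(-m)$, and $\zeta$ gives a pairing $N^\vee\otimes N^\vee\to\Q(m+1)$. Using both, we define
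$$\Delta_\zeta=\mu\cup\mu\in H^2_\cH(C,\Q(1))=\Pic(C_\C)\otimes\Q .$$
Equivalently, one lifts $\zeta$ to the absolute Hodge cohomology of $C\times C$, restricts to the diagonal and contracts the coefficients. The lift is unique by \eqref{abs}.

\subsection{Proof of Theorem \ref{D}}
Let $\wt V=V\oplus U'$ be as in \S\ref{ss:main}, and put $\wt W=\wt V^{[m]}$. Over $\cD(V)$ there is an orthogonal decomposition $\wt W^\vee=W^\vee\oplus Y$, where $Y$ is dual to the span of the monomials involving $U'$.

Choose finitely many theta classes $\eta^r(\phi)$ which generate $N$. For each of them, Lemma \ref{jets} provides a function $\phi'\in\cS(U')$ with $\theta_{U'}(1,\phi')=1$, and with $\theta_{U'}(u,\phi')=0$ for all $u$ homogeneous of degree between $1$ and $m$. By \eqref{restr}, the restriction of $\eta^r(\phi\otimes\phi')$ to $\cD(V)$ has components $\eta^r(\phi)$ in $W^\vee$ and $0$ in $Y$. Let $\wt S$ be a surface attached to $\wt V$ on which all these forms are defined. We may replace $C$ by a finite cover which maps to $\wt S$. Indeed $\Delta_\zeta$ is compatible with pullback, and the conclusion of the theorem is preserved by pushforward.

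Consider the classes of weight $m+1$ in $H^1(\wt S,\wt W^\vee)$ whose restriction to $C$ has no component in $H^1(C,Y)$. They form a polarisable Hodge structure. By Proposition \ref{degone}, its complexification contains the classes just constructed. So its image in $H^1(C,W^\vee)$ contains $N$, and we may choose a section over $N$. Lift this section to a class $\wt\mu\in H^1_\cH(\wt S,N^\vee\otimes\wt W^\vee)$. Then
$$\wt\mu|_C=\mu+\mu',$$
where $\mu'\in H^1_\cH(C,N^\vee\otimes Y)$ has trivial image in Betti cohomology.

By \eqref{abs}, $\mu'$ comes from $\Ext^1_{\rm MHS}(N,H^0(C,Y))$. So $\mu'\cup\mu'$ comes from an $\Ext^2$ of mixed Hodge structures, and it vanishes. The cross terms vanish because $Y$ is orthogonal to $W^\vee$. Hence $\Delta_\zeta$ is the restriction to $C$ of
$$\wt\mu\cup\wt\mu\in\Pic(\wt S_\C)\otimes\Q .$$

Let $\overline S$ be a smooth compactification of $\wt S$ over $\Qb$. Its N\'eron--Severi group is the same over $\Qb$ and over $\C$. So $\Pic(\wt S_\C)$ is generated by the images of $\Pic(\overline S_{\Qb})$ and $\Pic^0(\overline S)(\C)$. Finally, the Albanese variety of a unitary Shimura surface of this kind is of CM type \cite{MR}, \cite[\S4]{Liu}. So $\Pic^0(\overline S)$ is of CM type, and its image in $J$ lies in $J^{\rm cm}$. \qed

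\begin{thebibliography}{BMM16}

\bibitem[And96]{And} Y.~Andr\'e, \emph{Pour une th\'eorie inconditionnelle des motifs}, Publ. Math. IH\'ES \textbf{83} (1996).

\bibitem[Ara13]{Ara} D.~Arapura, \emph{An abelian category of motivic sheaves}, Adv. Math. \textbf{233} (2013).

\bibitem[Bei86]{Bei} A.~Beilinson, \emph{Notes on absolute Hodge cohomology}, Contemp. Math. \textbf{55} (1986).

\bibitem[BMM16]{BMM} N.~Bergeron, J.~Millson and C.~Moeglin, \emph{The Hodge conjecture and arithmetic quotients of complex balls}, Acta Math. \textbf{216} (2016).

\bibitem[BDP13]{BDP1} M.~Bertolini, H.~Darmon and K.~Prasanna, \emph{Generalized Heegner cycles and $p$-adic Rankin $L$-series}, Duke Math. J. \textbf{162} (2013).

\bibitem[BDP14]{BDP2} M.~Bertolini, H.~Darmon and K.~Prasanna, \emph{Chow--Heegner points on CM elliptic curves and values of $p$-adic $L$-functions}, Int. Math. Res. Not. (2014).

\bibitem[BW00]{BW} A.~Borel and N.~Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

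\bibitem[CV98]{CV} L.~Clozel and T.~N.~Venkataramana, \emph{Restriction of the holomorphic cohomology of a Shimura variety to a smaller Shimura variety}, Duke Math. J. \textbf{95} (1998).

\bibitem[DRS12]{DRS} H.~Darmon, V.~Rotger and I.~Sols, \emph{Iterated integrals, diagonal cycles and rational points on elliptic curves}, Publ. Math. Besan\c con (2012).

\bibitem[Del71]{Del} P.~Deligne, \emph{Travaux de Shimura}, S\'eminaire Bourbaki, exp.~389 (1971).

\bibitem[GR91]{GR} S.~Gelbart and J.~Rogawski, \emph{$L$-functions and Fourier--Jacobi coefficients for the unitary group $U(3)$}, Invent. Math. \textbf{105} (1991).

\bibitem[HZ01]{HZ} M.~Harris and S.~Zucker, \emph{Boundary cohomology of Shimura varieties, III}, M\'em. Soc. Math. Fr. \textbf{85} (2001).

\bibitem[HM17]{HMS} A.~Huber and S.~M\"uller-Stach, \emph{Periods and Nori motives}, Springer, 2017.

\bibitem[IP23]{IP} A.~Ichino and K.~Prasanna, \emph{Hodge classes and the Jacquet--Langlands correspondence}, Forum Math. Pi \textbf{11} (2023).

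\bibitem[Jan90]{Jan} U.~Jannsen, \emph{Mixed motives and algebraic $K$-theory}, Lecture Notes in Math. 1400, Springer, 1990.

\bibitem[Kaz77]{Kaz} D.~Kazhdan, \emph{Some applications of the Weil representation}, J. Analyse Math. \textbf{32} (1977).

\bibitem[Liu21]{Liu} Y.~Liu, \emph{Fourier--Jacobi cycles and arithmetic relative trace formula}, Camb. J. Math. \textbf{9} (2021).

\bibitem[MR92]{MR} V.~K.~Murty and D.~Ramakrishnan, \emph{The Albanese of unitary Shimura varieties}, in \emph{The zeta functions of Picard modular surfaces}, CRM, Montr\'eal, 1992.

\bibitem[Oda81]{Oda} T.~Oda, \emph{A note on the Albanese variety of an arithmetic quotient of the complex hyperball}, J. Fac. Sci. Univ. Tokyo Sect. IA \textbf{28} (1981).

\bibitem[Rag65]{Rag} M.~S.~Raghunathan, \emph{On the first cohomology of discrete subgroups of semisimple Lie groups}, Amer. J. Math. \textbf{87} (1965).

\bibitem[RZ93]{RVZ} F.~Rodriguez Villegas and D.~Zagier, \emph{Square roots of central values of Hecke $L$-series}, in \emph{Advances in number theory}, Oxford Univ. Press, 1993.

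\bibitem[Sai90]{Sai} M.~Saito, \emph{Mixed Hodge modules}, Publ. Res. Inst. Math. Sci. \textbf{26} (1990).

\bibitem[Wei64]{Weil} A.~Weil, \emph{Sur certains groupes d'op\'erateurs unitaires}, Acta Math. \textbf{111} (1964).

\bibitem[Yan97]{Yang} T.~Yang, \emph{Theta functions and Hecke $L$-functions}, J. reine angew. Math. \textbf{485} (1997).

\bibitem[YZZ09]{YZZ} X.~Yuan, S.-W.~Zhang and W.~Zhang, \emph{The Gross--Kohnen--Zagier theorem over totally real fields}, Compos. Math. \textbf{145} (2009).

\bibitem[Zuc79]{Zuc} S.~Zucker, \emph{Hodge theory with degenerating coefficients: $L_2$ cohomology in the Poincar\'e metric}, Ann. of Math. \textbf{109} (1979).

\end{thebibliography}

\end{document}
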